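# Sampling a Polytope in Õ(n) Iterations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We sample uniformly from a polytope with $m$ constraints in $\mathbb R^n$ in $\tilde O(n)$ iterations from a warm start. Each iteration takes expected time $\tilde O(\mathrm{nnz}(A)+n^\omega)$, and the dependence on the accuracy is polylogarithmic. The best previous bounds were $\tilde O(m)$ and $\tilde O(n^2)$ iterations, each of cost $\tilde O(mn^{\omega-1})$. Without a warm start we use $\tilde O(\min\{\sqrt{mn},n^{3/2}\})$ iterations. The algorithm is a Gibbs sampler whose auxiliary variable is the transcript of a randomized, regularized Lewis-weight iteration.

## 1. Introduction

Let
$$K=\{x\in\mathbb R^n: s_i(x)>0\text{ for }i=1,\dots,m\},\qquad s_i(x)=a_i^\top x-b_i,$$
be nonempty and bounded. The matrix $A$ with rows $a_i^\top$ has no zero row, so $n<m\le \mathrm{nnz}(A)$.

For linear programming over $K$, Lee and Sidford [LS] used Lewis weights to replace $m$ by $n$ in the iteration count of the logarithmic barrier. We study the corresponding question for sampling. The table lists the main known bounds, without logarithmic factors.

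| Reference | Iterations | Start | Cost per iteration |
|---|---|---|---|
| Kannan–Narayanan [KN] | $mn$ | warm | $mn^{\omega-1}$ |
| Chen–Dwivedi–Wainwright–Yu [CDWY] | $n^{5/2}$ | warm | $mn^{\omega-1}$ |
| Lee–Vempala [LV] | $mn^{2/3}$ | cold | $mn^{\omega-1}$ |
| Gatmiry–Kelner–Vempala [GKV] | $m^{1/3}n^{4/3}$ | cold | exact Hamiltonian flow |
| Kook [K] | $n^{41/16}$ | cold | $mn^{\omega-1}$ |
| Chen–Kook [CK], Lu [Lu] | $n^2$ | warm | $mn^{\omega-1}$ |
| Gu–Shi–Tian–Yang [GSTY] | $m$ | cold | $mn^{\omega-1}$ |
| **Theorem 1** | $n$ | warm | $\mathrm{nnz}(A)+n^\omega$ |
| **Theorem 2** | $\min\{\sqrt{mn},n^{3/2}\}$ | cold | $\mathrm{nnz}(A)+n^\omega$ |

General-purpose samplers use $\tilde O(n^2)$ membership queries from a warm start, but for this bound the body must first be put in near-isotropic position.

The bound of [GSTY] matches the Poincaré constant $m$ of the logarithmic barrier. Their framework requires the barrier to be a log-Laplace transform. They point out that the Lee–Sidford barrier is not one, and leave the use of better barriers open [GSTY, Remark 1]. We obtain the replacement of $m$ by $n$ without using such a barrier.

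### Results

We work in the real RAM model, with unit-cost elementary functions and unit-cost uniform and Gaussian samples. Multiplication, inversion and Cholesky factorization of $n\times n$ matrices cost $\tilde O(n^\omega)$. We assume that some $R\ge\operatorname{diam}K$ is known. The bounds in Theorem 1 do not depend on $R$.

A law $\mu$ is *$M$-warm* for $\pi$ if $\int(d\mu/d\pi)^2\,d\pi\le M$.

**Theorem 1.** Let $Q$ be a convex polynomial of degree at most two, and let $0\le\beta\le n/m$. Put $\kappa=\min\{n,1/\beta\}$ and
$$\pi(x)\propto e^{-Q(x)}\prod_i s_i(x)^\beta\qquad(x\in K).$$
Given $\varepsilon\in(0,1/2)$, $M\geq 1$, and a sample from an $M$-warm law, one can sample within total variation distance $\varepsilon$ of $\pi$ in $O(\kappa\log^5(mM/\varepsilon))$ iterations. From every point of $K$, an iteration has expected cost $(\mathrm{nnz}(A)+n^\omega)\log^{O(1)}(mM/\varepsilon)$.

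The case $\beta=0$, $\kappa=n$ covers uniform, exponential and truncated Gaussian distributions.

**Theorem 2.** Given $\varepsilon\in(0,1/2)$ and a ball $B(x_0,r)\subseteq K$, one can sample within total variation distance $\varepsilon$ of the uniform law on $K$ in
$$\tilde O\big(\min\{\sqrt{mn},\,n^{3/2}\}\,\log(R/r)\big)$$
iterations, each of expected cost $\tilde O(\mathrm{nnz}(A)+n^\omega)$. Here $\tilde O$ hides powers of $\log(m\log(R/r)/\varepsilon)$.

Theorem 2 matches [GSTY] up to logarithms when $m=\tilde O(n)$, and is polynomially faster whenever $m\ge n^{1+\Omega(1)}$. We do not prove an $\tilde O(n)$ bound from a cold start for general $m$.

### Method and credit

Our weight iteration shares its inner floor with Song's treatment of Lewis weights for linear programming [S]. He places the floor $n/m$ inside the leverage-score fixed point $w=n/m+\sigma(w)$. The total weight is then $O(n)$, and the relevant logarithm is $\log(m/n)$. He tracks the weights with fresh sketches, each drawn after its query is fixed. A fixed point with an inner floor also appears in [CDWY].

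We run a sampled leverage-score iteration at the current point $x$, and resample $x$ conditionally on the whole transcript. Three properties make this work.

1. Leverage scores sum to at most $n$, so only $\tilde O(n)$ slacks are observed. This gives the spectral gap.
2. After about $\log(m/n)$ rounds, the transcript determines all $m$ slacks to small relative error.
3. Given the transcript, the weight of constraint $i$ is an explicit function of $s_i(x)$ alone. We therefore never differentiate or normalize true Lewis weights.

The multiplicative form of the iteration follows Cohen, Cousins, Lee and Yang [CCLY]. Its analysis uses Clarkson's weight doubling [C] and the sampling argument of [CLM+]. The outer scheme is a proximal sampler in the sense of [LST], and exponential observations of slacks are used in [GSTY]. To make the conditional law sparse we adapt Poisson minibatching [ZD].

## 2. Tools

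We use the following known results, together with Pinsker's inequality and the chain rule for KL divergence.

**(T1) Mecke formula** [LP]. For a Poisson process $\Pi$ with finite intensity measure $\eta$ and any $F\ge0$,
$$\mathbb E\sum_{p\in\Pi}F(p,\Pi)=\int\mathbb E\,F(p,\Pi\cup\{p\})\,d\eta(p).$$

**(T2) Localization** [KLS, FG]. Let $f_1,\dots,f_4\geq0$ be bounded with bounded support, with $f_1,f_2$ upper and $f_3,f_4$ lower semicontinuous. Suppose $\int f_1\int f_2\le\int f_3\int f_4$ holds for every log-concave probability measure on a segment or a point. Then it holds for Lebesgue measure.

**(T3) Cheeger's inequality** [LaS]. A reversible chain with conductance $\Phi$ has spectral gap $\Omega(\Phi^2)$.

**(T4) Functional inequalities** [BGL]. Let $\nu\propto e^{-V}$ on $\mathbb R^n$, with $V$ $\frac12$-strongly convex. Then
$$\operatorname{Var}_\nu f\le2\,\mathbb E_\nu|\nabla f|^2,\qquad \mathrm{KL}(\mu\|\nu)\le\mathbb E_\mu|\nabla\log(\mu/\nu)|^2,\qquad W_2^2(\mu,\nu)\le4\,\mathrm{KL}(\mu\|\nu).$$

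**(T5) Coordinate Gibbs sampling** [ALZ, Theorem 3.2]. Suppose in addition that $\nabla V$ is $\frac32$-Lipschitz. Resampling a uniformly random coordinate from its conditional law multiplies $\mathrm{KL}(\cdot\|\nu)$ by at most $1-\frac1{3n}$.

**(T6) Variance bounds** [BL, FMW]. Let $\nu\propto e^{-V}$ on an open convex subset of $\mathbb R^n$, with $\nabla^2V\succ0$. Then $\operatorname{Var}_\nu f\le\mathbb E_\nu[\nabla f^\top(\nabla^2V)^{-1}\nabla f]$ and $\operatorname{Var}_\nu V\le n$.

## 3. The Markov chain

Fix an integer $L\ge C_0\log m$ and set
$$v=\frac nm,\qquad T=\Big\lceil\log_2\frac{6L}{v}\Big\rceil,\qquad\rho=\frac1{8T},\qquad\tau=\frac{64L}{\rho^2},\qquad\delta=e^{-L/2}.$$
Then $T=O(L)$. We take the absolute constant $C_0$ so large that $(T+3)me^{-L}\le\delta\le1/100$.

From $x\in K$ we generate a transcript in three stages.

**Stage 1: the weight iteration.** Put $H_0=R^{-2}I$, and let $\lambda_{i,0}$ be the constant function $v$ on $(0,\infty)$. For $k=0,\dots,T-1$ do the following.

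- Independently for each $i$, draw $N_{ik}\sim\mathrm{Poisson}(\lambda_{ik}(s_i(x)))$. Then draw $N_{ik}$ independent *marks* $u$, exponential with rate $s_i(x)$.
- Set $H_{k+1}=H_k+\sum_{(i,u)}u^2a_ia_i^\top$, summing over the marks of this round.
- Draw $16L$ fresh independent vectors $g_j\sim\mathcal N(0,H_{k+1}^{-1})$. Let $c_{ik}$ be the average of $(a_i^\top g_j)^2$.
- Define the functions
$$\lambda_{i,k+1}(s)=v+4\lambda_{ik}(s)\,\frac{c_{ik}}{c_{ik}+s^2}.\tag{1}$$

Write $H=H_T$, $\lambda_i=\sum_{k<T}\lambda_{ik}$ and $N_i=\sum_{k<T}N_{ik}$. Define
$$f_i(s)=\lambda_i(s)-\sum_{k<T}N_{ik}\log\lambda_{ik}(s)-(N_i+\beta)\log s+s\sum_{\text{marks }u\text{ of }i}u.$$

**Stage 2: a noisy location.** Draw $y\sim\mathcal N(x,(\tau H)^{-1})$. If $y\notin K$, stop.

**Stage 3: cancellation.** Put
$$\hat s_i=s_i(y),\qquad t_i(z)=\frac{s_i(z)-\hat s_i}{\rho\hat s_i},\qquad\Gamma(z)=\max_i|t_i(z)|,\qquad\Lambda_i=\lambda_i(\hat s_i)+N_i.$$
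For $|t|\le1$ define
$$\mu_i(t)=\Lambda_i-\big[f_i(\hat s_i(1+\rho t))-f_i(\hat s_i)-\rho\hat s_if_i'(\hat s_i)\,t\big].\tag{2}$$
For $|t|>1$ put $\mu_i(t)=\mu_i(\operatorname{sign}t)$. Lemma 3 shows that $\mu_i>0$. Independently for each $i$, draw $J_i\sim\mathrm{Poisson}(\mu_i(t_i(x)))$ and then $J_i$ independent marks $\zeta\sim\mathcal N(t_i(x),1)$.

The transcript $D$ consists of all these random draws. Denote its law by $\mathcal D_x$. The matrix $H$ and the functions $\lambda_{ik},f_i,t_i,\mu_i$ are determined by $D$, without reference to $x$.

Let $\pi_D$ be the conditional law of $x$ given $D$ when $x\sim\pi$. The **ideal chain** $P$ draws $D\sim\mathcal D_x$ and moves to a sample of $\pi_D$. Since
$$\langle f,Pg\rangle_\pi=\mathbb E\big[\mathbb E[f\mid D]\,\mathbb E[g\mid D]\big],$$
the chain is reversible for $\pi$ and positive semidefinite.

## 4. Properties of the transcript

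**Lemma 3 (regularity).** For $k<T$ we have $|s\lambda_{ik}'(s)|\le2T\lambda_{ik}(s)$. If $y\in K$, then on $[-1,1]$,
$$\tfrac78\Lambda_i\le\mu_i\le\tfrac98\Lambda_i,\qquad|(\log\mu_i)'|\le\tfrac27,\qquad|(\log\mu_i)''|\le\tfrac12.$$

*Proof.* By (1), $\lambda_{ik}/v$ is a sum of products, each of at most $k$ factors of the form $4c/(c+s^2)$. As a function of $\log s$, the logarithm of such a factor has first derivative in $[-2,0]$ and second derivative in $[-1,0]$. Hence
$$|s\lambda_{ik}'|\le2k\lambda_{ik},\qquad|s^2\lambda_{ik}''|\le(4k^2+3k)\lambda_{ik}\le4T^2\lambda_{ik}.$$
It follows that $s^2|(\log\lambda_{ik})''|\le8T^2$. Since $\beta\le v\le\lambda_i(s)$,
$$s^2|f_i''(s)|\le9T^2(\lambda_i(s)+N_i).$$

Let $s=\hat s_i(1+\rho t)$ with $|t|\le1$. Then $s\ge\frac78\hat s_i$ and $|\log(s/\hat s_i)|\le1/(7T)$, so
$$e^{-2/7}\le\lambda_i(s)/\lambda_i(\hat s_i)\le e^{2/7}.\tag{3}$$
Therefore $|\mu_i''|\le9T^2\rho^2e^{2/7}(8/7)^2\Lambda_i\le\Lambda_i/4$.

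We have $\mu_i(0)=\Lambda_i$ and $\mu_i'(0)=0$. Thus $|\mu_i'|\le\Lambda_i/4$ and $|\mu_i-\Lambda_i|\le\Lambda_i/8$. The claims follow, the last because $\frac27+\frac4{49}<\frac12$. ∎

For the rest of this section fix $x\in K$ and write $s_i=s_i(x)$. Put
$$w_i=\mathbb E\,\lambda_i(s_i)=\mathbb E\,N_i.$$

**Lemma 4 (mass).** We have $w_i\le12T$ for every $i$, and $\sum_iw_i\le12Tn$.

*Proof.* Define the expected leverage score
$$\sigma_{ik}=\mathbb E\sum_{\text{marks }u\text{ of }i\text{ in round }k}u^2a_i^\top H_{k+1}^{-1}a_i.$$
The matrix $H_{k+1}$ dominates the sum of the terms $u^2a_ia_i^\top$ of round $k$. Hence $\sigma_{ik}\le1$ and $\sum_i\sigma_{ik}\le n$.

Let $q=a_i^\top H_{k+1}^{-1}a_i/s_i^2$. Given the earlier rounds, the marks of round $k$ form a Poisson process. By the Sherman–Morrison formula, an added mark $u=Z/s_i$ of constraint $i$ has leverage score $Z^2q/(1+Z^2q)$. So (T1) gives, with $Z$ an independent standard exponential variable,
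$$\sigma_{ik}=\mathbb E\Big[\lambda_{ik}(s_i)\frac{Z^2q}{1+Z^2q}\Big]\ge\frac1e\,\mathbb E\Big[\lambda_{ik}(s_i)\frac q{1+q}\Big].$$

The vectors $g_j$ are drawn after $H_{k+1}$ and $\lambda_{ik}$ are fixed, so $c_{ik}/s_i^2$ has conditional mean $q$. The function $t/(1+t)$ is concave. Jensen's inequality and (1) now give
$$\mathbb E\,\lambda_{i,k+1}(s_i)\le v+4e\,\sigma_{ik}\le v+11\sigma_{ik}.$$
Sum over the rounds, using $v\le1$ and $mv=n$. ∎

Let $\mathcal G_0$ be the event that $y\in K$ and $\Gamma(x)\le\frac12$. On this event, (3) gives $\Lambda_i\le2\lambda_i(s_i)+N_i$. Hence
$$\mathbb E[\mathbf 1_{\mathcal G_0}\Lambda_i]\le3w_i.\tag{4}$$
Let $\mathcal G$ be the event that $\mathcal G_0$ holds and
$$a_i^\top(\tau H)^{-1}a_i\le(\rho\hat s_i)^2\quad\text{for all }i.\tag{5}$$

**Lemma 5 (coverage).** For every $x\in K$, $\Pr[\mathcal G]\ge1-\delta$.

*Proof.* Fix $i$ and consider two bad events.

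- Some round has $c_{ik}<\frac12a_i^\top H_{k+1}^{-1}a_i$. Since $\Pr[\chi^2_{16L}<8L]\le e^{-L}$, this has probability at most $Te^{-L}$.
- We have $\lambda_{i,T-1}(s_i)\ge3L$, but the last round has no mark of $i$ with $us_i\ge1$. This has probability at most $e^{-3L/e}\le e^{-L}$.

If neither occurs, we claim that $a_i^\top H^{-1}a_i\le2s_i^2$. Suppose not. Since $H_{k+1}\preceq H$, every round has $c_{ik}\ge s_i^2$. By (1), $\lambda_{ik}(s_i)$ at least doubles in every round, so $\lambda_{i,T-1}(s_i)\ge2^{T-1}v\ge3L$. Some mark of $i$ therefore has $us_i\ge1$. Then $H\succeq a_ia_i^\top/s_i^2$, which gives $a_i^\top H^{-1}a_i\le s_i^2$, a contradiction.

Given such an outcome of Stage 1, $a_i^\top(y-x)$ is a centered Gaussian of variance at most $2s_i^2/\tau$. Its absolute value exceeds $\rho s_i/4$ with probability at most $2e^{-\tau\rho^2/64}=2e^{-L}$.

By a union bound, with probability at least $1-(T+3)me^{-L}$, every $i$ satisfies
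$$|\hat s_i-s_i|\le\rho s_i/4,\qquad a_i^\top(\tau H)^{-1}a_i\le\rho^2s_i^2/(32L).$$
These inequalities imply $\mathcal G$. ∎

## 5. The spectral gap

For $x\in K$ and $h\in\mathbb R^n$, put $\Delta_i=a_i^\top h/s_i(x)$ and define the mixed norm
$$\|h\|_x=\max\{\|\Delta\|_\infty,\ \sqrt\beta\,\|\Delta\|_2\}.$$
Let $d=c_0/\sqrt{\tau T\kappa}$, where $c_0\in(0,1]$ is a small absolute constant.

**Lemma 6 (overlap).** If $x,x'\in K$ and $\|x'-x\|_x\le d$, then $\mathrm{TV}(\mathcal D_x,\mathcal D_{x'})\le\frac12$.

*Proof.* Put $h=x'-x$. Then $\|\Delta\|_\infty\le d\le\rho/4$. By Lemma 4,
$$W:=\sum_iw_i\Delta_i^2\le12T\min\{n\|\Delta\|_\infty^2,\|\Delta\|_2^2\}\le12T\kappa d^2.$$

Consider two marked Poisson samples with rates $\lambda$ and $\lambda e^\theta$, where $|\theta|\le1$, and with mark laws $p$ and $p'$. Their KL divergence is
$$\lambda(e^\theta-1-\theta)+\lambda\,\mathrm{KL}(p\|p')\le\lambda\big(\theta^2+\mathrm{KL}(p\|p')\big).\tag{6}$$
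We compare each draw under $x$ and $x'$, given the same earlier transcript. Expectations are under $\mathcal D_x$.

*Stage 1.* Lemma 3 gives $|\theta|\le4T|\Delta_i|\le1$. The exponential marks have divergence $\Delta_i-\log(1+\Delta_i)\le\Delta_i^2$. The vectors $g_j$ have the same conditional law under both points. So this stage contributes at most $17T^2W$.

*Stage 2.* Each mark of $i$ has $\mathbb Eu^2=2/s_i(x)^2$. Also $|h|\le R\|\Delta\|_\infty$, because for $h\neq0$ the point $x+h/\|\Delta\|_\infty$ lies in $\overline K$. The contribution is therefore
$$\tfrac\tau2\,\mathbb E[h^\top Hh]=\tfrac\tau2\big(|h|^2/R^2+2W\big)\le\tau(d^2+W).$$

*Stage 3.* On $\mathcal G_0$ we have $|t_i(x')-t_i(x)|\le9T|\Delta_i|\le1$. The function $\log\mu_i$ is $\frac27$-Lipschitz on $\mathbb R$. By (6), the conditional divergence on $\mathcal G_0$ is at most
$$\sum_i\tfrac98\Lambda_i\big(\tfrac4{49}+\tfrac12\big)(9T\Delta_i)^2\le81T^2\sum_i\Lambda_i\Delta_i^2.$$
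By (4), its expectation over $\mathcal G_0$ is at most $243T^2W$.

Apply Pinsker's inequality to the first two stages jointly, and to the third conditionally. With Lemma 5 and Jensen's inequality, this gives
$$\mathrm{TV}(\mathcal D_x,\mathcal D_{x'})\le\sqrt{17T^2W+\tau(d^2+W)}+\delta+\sqrt{243T^2W}=\delta+O(c_0).$$
Choose $c_0$ small enough. ∎

The next lemma is a variant of the cross-ratio and Dikin-metric isoperimetric inequalities [LoV, KV]. We prove the form we need. Write $\phi=-\sum_i\log s_i$.

**Lemma 7 (isoperimetry).** Let $S_1,S_2,S_3$ be a measurable partition of $K$, with $\|x'-x\|_x\ge d$ for all $x\in S_1$ and $x'\in S_2$. Then
$$\pi(S_3)\ge\tfrac d{10}\,\pi(S_1)\pi(S_2).$$

*Proof.* By inner regularity we may assume that $S_1$ and $S_2$ are compact. Apply (T2) to $\frac d{10}\pi\mathbf 1_{S_1}$, $\pi\mathbf 1_{S_2}$, $\pi\mathbf 1_{S_3}$ and $\pi\mathbf 1_K$. It then suffices to treat a probability density $p=e^{-V}$ on an open segment $I\subseteq K$, with $V-\beta\phi$ convex.

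Take any affine parametrization $x+th$ of the line. Let $F$ be the distribution function of $p$, and let $\ell(t)=1/\|h\|_{x+th}$. We claim that at each point of $I$,
$$\min\{F(t),1-F(t)\}\le5\,\ell(t)\,p(t).\tag{7}$$
Fix $t$ and write $\ell=\ell(t)$. After reversing the direction if necessary, $V$ has a subgradient $g\ge0$ at $t$. There are three cases.

- If $g\ge1/\ell$, convexity gives $1-F(t)\le\ell p(t)$.
- Suppose $g<1/\ell$ and the $\ell_\infty$ term attains the mixed norm. Then some slack vanishes at $t+\ell$ or at $t-\ell$, so $I$ ends within distance $\ell$ on that side. There $p\le e\,p(t)$, so that side has mass at most $e\ell p(t)$.
- Otherwise $\beta\phi''(t)=\ell^{-2}$. Every slack at most doubles on $[t,t+\ell]$, so $\beta\phi''\ge1/(4\ell^2)$ on the part of this interval inside $I$. Thus $V$ is nondecreasing after $t$ and has slope at least $1/(4\ell)$ after $t+\ell$. This gives $1-F(t)\le5\ell p(t)$.

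This proves (7).

Call a component of $I\setminus(S_1\cup S_2)$ a *gap* if it has endpoints $x\in S_1\cap I$ and $x'\in S_2\cap I$. Parametrize the line by $x+t(x'-x)$ and put $\alpha=\|x'-x\|_x\ge d$. At time $t\in[0,1]$ each slack has grown by a factor of at most $1+t\alpha$. Hence
$$\int_0^1\frac{dt}{\ell(t)}\ge\int_0^1\frac{\alpha\,dt}{1+t\alpha}\ge\log(1+d)\ge\frac d2.$$
By (7), the mass of a gap is at least $d/10$ times the product of the masses on its two sides.

Any point of $S_1\cap I$ and any point of $S_2\cap I$ are separated by a gap. So these products sum to at least $p(S_1)p(S_2)$. Summing over the gaps proves the lemma. ∎

**Proposition 8.** The spectral gap of $P$ is $\Omega(1/(\kappa T^3L))$.

*Proof.* Let $\pi(S)\le\frac12$ and put $\mathcal F=\int_SP(x,S^c)\,d\pi=\int_{S^c}P(x,S)\,d\pi$. Define
$$S_1=\{x\in S:P(x,S^c)<\tfrac14\},\qquad S_2=\{x\in S^c:P(x,S)<\tfrac14\},$$
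and let $S_3$ be the rest of $K$. For $x\in S_1$ and $x'\in S_2$,
$$\mathrm{TV}(\mathcal D_x,\mathcal D_{x'})\ge\mathrm{TV}(P(x,\cdot),P(x',\cdot))>\tfrac12.$$
So $\|x'-x\|_x>d$ by Lemma 6.

If $\pi(S_1)\le\pi(S)/2$ or $\pi(S_2)\le\pi(S^c)/2$, then $\mathcal F\ge\pi(S)/8$. Otherwise Lemma 7 gives $\mathcal F\ge\pi(S_3)/8\ge d\,\pi(S)/640$. By (T3) the gap is $\Omega(d^2)$, and $d^{-2}=O(\kappa T^3L)$. ∎

## 6. Implementing an iteration

### The conditional law is sparse and well conditioned

Fix a transcript with $y\in K$. As a function of the unknown point $z$, the Stage 1 likelihood times $\prod_is_i(z)^\beta$ is proportional to $\exp(-\sum_if_i(s_i(z)))$. The densities of the vectors $g_j$ do not involve $z$. So on $K$,
$$\pi_D(z)\propto\exp\Big(-Q(z)-\tfrac\tau2(z-y)^\top H(z-y)-\sum_i\big[f_i(s_i(z))+\mu_i(t_i(z))\big]\Big)\prod_{(i,\zeta)}\mu_i(t_i(z))\,e^{-(t_i(z)-\zeta)^2/2},$$
where the product is over the Stage 3 marks.

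By (2), each bracket $f_i(s_i(z))+\mu_i(t_i(z))$ is affine in $z$ on the set $\{\Gamma\le1\}\subseteq K$. Stage 3 was designed to produce this cancellation.

Let $\psi_i$ equal $\log\mu_i$ on $[-1,1]$, extended to $\mathbb R$ by its tangent lines at $\pm1$. Define on all of $\mathbb R^n$
$$U(z)=Q(z)+\tfrac\tau2(z-y)^\top H(z-y)+\sum_if_i'(\hat s_i)\,a_i^\top z+\sum_{(i,\zeta)}\Big[\tfrac12(t_i(z)-\zeta)^2-\psi_i(t_i(z))\Big],$$
and let $\nu_D\propto e^{-U}$. Then $\pi_D$ and $\nu_D$ are proportional on $\{\Gamma\le1\}$.

Put
$$G=\nabla^2Q+\tau H+\sum_i\frac{J_i\,a_ia_i^\top}{(\rho\hat s_i)^2}.$$
By Lemma 3, each $\psi_i'$ is $\frac12$-Lipschitz. So $\nabla U$ is Lipschitz, and almost everywhere
$$\tfrac12G\preceq\nabla^2U\preceq\tfrac32G.\tag{8}$$
If $y\notin K$, set $\nu_D=\pi_D$.

**Lemma 9.** If $x\sim\pi$ and $D\sim\mathcal D_x$, then $\mathbb E\,\mathrm{TV}(\pi_D,\nu_D)\le17\delta$.

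*Proof.* Let $\eta=\Pr[\mathcal G^c\mid D]$, so that $\mathbb E\eta\le\delta$ by Lemma 5. We show that $\mathrm{TV}(\pi_D,\nu_D)\le17\eta$, and may assume $\eta\le\frac12$. The conditions $y\in K$ and (5) depend only on $D$, so they hold, and $\pi_D(\Gamma>\frac12)=\eta$.

Put $E_1=\{\Gamma\le\frac12\}$, $E_2=\{\frac12<\Gamma\le1\}$ and $E_3=\{\Gamma>1\}$. By proportionality,
$$\nu_D(E_2)/\nu_D(E_1)=\pi_D(E_2)/\pi_D(E_1)\le2\eta.$$
By (5) and $G\succeq\tau H$, the function $\Gamma$ is 1-Lipschitz in the norm defined by $G$. Apply the Poincaré inequality of (T4), in that norm, to $\chi=\min\{1,(2\Gamma-1)_+\}$:
$$\nu_D(E_1)\,\nu_D(E_3)\le\operatorname{Var}_{\nu_D}\chi\le8\,\nu_D(E_2).$$
Hence $\nu_D(E_3)\le16\eta$, while $\pi_D(E_3)\le\eta$. The two laws agree after conditioning on $E_3^c$, which proves the claim. ∎

### The algorithm

One iteration $\widetilde P$ from $x$ is as follows.

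1. Run Stages 1 and 2. If $\mathcal G_0$ fails, stay at $x$. Otherwise run Stage 3.
2. Compute $B$ with $B^\top GB=I$, and put $V(\xi)=U(x+B\xi)$. If $|\nabla V(0)|^2>n/\delta$, stay at $x$.
3. Start from $\xi\sim\mathcal N(0,I)$ and make $\lceil3n\log(3n/\delta^3)\rceil$ random coordinate Gibbs updates for $\nu\propto e^{-V}$.
4. Move to $x+B\xi$ if this point lies in $K$. Otherwise stay at $x$.

**Proposition 10.** We have $\int\mathrm{TV}(\widetilde P(x,\cdot),P(x,\cdot))\,d\pi(x)\le40\delta$. From every $x\in K$, the expected cost of $\widetilde P$ is $(\mathrm{nnz}(A)+n^\omega)L^{O(1)}$.

*Proof. Error.* Let $x\sim\pi$, and give both chains the same transcript. Step 1 stops with probability at most $\delta$.

Integration by parts and (8) give $\mathbb E_{\nu_D}[\nabla U^\top G^{-1}\nabla U]\le3n/2$. Given $D$, the point $x$ has law $\pi_D$. By Markov's inequality and Lemma 9, Step 2 stops with probability at most $\frac32\delta+17\delta$.

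Suppose Step 3 is reached. By (8), the map $\xi\mapsto\nabla V(\xi)-\xi$ is $\frac12$-Lipschitz. So (T4) gives
$$\mathrm{KL}(\mathcal N(0,I)\|\nu)\le\mathbb E|\nabla V(\xi)-\xi|^2\le2n/\delta+n/2\le3n/\delta.\tag{9}$$
By (T5) and Pinsker's inequality, the final law of $x+B\xi$ is within $\delta$ of $\nu_D$. By Lemma 9, replacing $\nu_D$ by $\pi_D$ costs another $17\delta$ on average. A sample of $\pi_D$ lies in $K$, so Step 4 adds no error. The total is at most $40\delta$.

*Cost of the transcript.* A Poisson variable with mean $\lambda$ can be sampled in expected time $O(1+\lambda)$. By Lemma 4, Lemma 3 and (4), the algorithm draws $O(Tn)$ marks in expectation. A sum of $N$ rank-one matrices costs $\tilde O((1+N/n)n^\omega)$ by blocked multiplication. Each round also needs one factorization and $O(L)$ products of $A$ with a vector. By (1), each of $f_i,f_i',\psi_i,\psi_i'$ can be evaluated in time $O(T)$. All of this is within the claimed bound.

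*Cost of Step 3.* Put $J=\sum_iJ_i$ and $\tilde a_i=B^\top a_i/(\rho\hat s_i)$. Then
$$V(\xi)=\tfrac12|\xi|^2+(\text{an affine function of }\xi)-\sum_{i:J_i>0}J_i\,\psi_i\big(t_i(x)+\tilde a_i^\top\xi\big).$$
Computing this representation costs $\tilde O(\mathrm{nnz}(A)+(1+J/n)n^\omega)$. We maintain the at most $J$ inner products $\tilde a_i^\top\xi$. The restriction $\varphi$ of $V$ to a coordinate line, and its derivative, can then be evaluated in time $O(1+JT)$.

We sample exactly from $e^{-\varphi}$ as follows. Since $\frac12\le\varphi''\le\frac32$, the update $t\leftarrow t-\varphi'(t)$ at least halves $|\varphi'|$. Start at the current coordinate and repeat until $|\varphi'(t_0)|\le1$. Then use rejection sampling with the Gaussian envelope
$$\exp\big(-\varphi(t_0)-\varphi'(t_0)(t-t_0)-\tfrac14(t-t_0)^2\big).$$
The acceptance probability is at least $e^{-2/3}/\sqrt3>\frac14$.

It remains to count the halvings. By (9) and (T5), the law of every Gibbs iterate has divergence at most $3n/\delta$ from $\nu$. The transport inequality in (T4), the Lipschitz bound on $\nabla V$, and $\mathbb E_\nu|\nabla V|^2\le3n/2$ then give $\mathbb E|\nabla V(\xi)|^2=O(n/\delta)$ at every iterate. By Jensen's inequality, an update needs $O(\log(n/\delta))=O(L)$ halvings in expectation.

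There are $O(nL)$ updates and $\mathbb EJ=O(Tn)$. So the updates have expected total cost $n^2L^{O(1)}$. ∎

### Proof of Theorem 1

Take $L=\lceil C_1\log(mM/\varepsilon)\rceil$ and run $\widetilde P$ for
$$N=\lceil C_2\,\kappa T^3L\log(M/\varepsilon)\rceil=O(\kappa L^5)$$
iterations from the $M$-warm law $\mu$. Since $P$ is positive semidefinite, Proposition 8 gives $\mathrm{TV}(\mu P^N,\pi)\le\varepsilon/2$ for a large absolute constant $C_2$.

Every $\mu P^j$ is $M$-warm. By Cauchy–Schwarz and Proposition 10,
$$\mathrm{TV}(\mu\widetilde P^N,\mu P^N)\le\sum_{j<N}\int\mathrm{TV}(\widetilde P(x,\cdot),P(x,\cdot))\,d(\mu P^j)(x)\le N\sqrt{40M\delta}.$$
Since $\delta=e^{-L/2}$ and $N=O(mL^5)$, this is at most $\varepsilon/2$ for a large absolute constant $C_1$. Proposition 10 gives the cost. ∎

## 7. Cold start: proof of Theorem 2

We anneal, as in [KV, GSTY], through the laws
$$\pi_{\beta,\gamma}\propto\exp\big(-\beta\phi(x)-\gamma|x-x_0|^2\big)\quad\text{on }K,\qquad0\le\beta\le v,\quad\gamma\ge0.$$
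Theorem 1 applies to each of them.

**Variance bounds.** We have $\nabla\phi^\top(\nabla^2\phi)^{-1}\nabla\phi\le m$. So (T6) gives $\operatorname{Var}\phi\le m/\beta$ under $\pi_{\beta,\gamma}$ for $\beta>0$. When $\beta=v$, both $v\phi$ and the full potential have variance at most $n$. Hence
$$\operatorname{Var}_{\pi_{v,\gamma}}|x-x_0|^2\le4n/\gamma^2.$$

Consider any family of densities $p_\theta=e^{-\theta F}p_0/Z(\theta)$. Since $(\log Z)''(\theta)=\operatorname{Var}_{p_\theta}F$, for $\theta>\theta'$ we have
$$\log\int\frac{p_\theta^2}{p_{\theta'}}=\log\frac{Z(2\theta-\theta')Z(\theta')}{Z(\theta)^2}\le(\theta-\theta')^2\max_{\theta''\in[\theta',\,2\theta-\theta']}\operatorname{Var}_{p_{\theta''}}F.\tag{10}$$

**Initialization.** Put $\gamma_0=4n^3/r^2$. Draw $x\sim\mathcal N(x_0,I/(2\gamma_0))$ conditioned on $X\le\frac12$, where $X=n|x-x_0|/r$. Before conditioning, $X^2$ has the law of $\chi_n^2/(8n)$. So the conditioning event has probability at least $\frac12$, and $\mathbb Ee^X\le e^{1/4}\,\mathbb Ee^{X^2}\le2$.

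We have $|s_i(x)/s_i(x_0)-1|\le X/n$. The factor $\prod_i(s_i(x)/s_i(x_0))^v$ is therefore at most $e^X$ on $K$, and at least $\frac12$ when $X\le\frac12$. So our sample has density at most $8$ relative to $\pi_{v,\gamma_0}$.

**Removing the Gaussian.** Keep $\beta=v$. Repeatedly divide $\gamma$ by $1+n^{-1/2}$ until $\gamma\le R^{-2}$, and then set $\gamma=0$. By (10), each law is $e^4$-warm for the next. In the last transition the density ratio is at most $e$.

There are $O(\sqrt n\log(nR/r))$ phases. Each has $\kappa=\min\{n,m/n\}\le\min\{n,\sqrt m\}$.

**Removing the barrier.** Keep $\gamma=0$ and use $\beta_j=\min\{j^2,n\}/m$ for $j=\lceil\sqrt n\rceil,\dots,1,0$. For $j\ge1$, (10) bounds the logarithm of the warmness of $\pi_{\beta_{j+1},0}$ for $\pi_{\beta_j,0}$ by $(2j+1)^2/j^2\le9$.

In the last transition, the density of $\pi_{1/m,0}$ is proportional to the geometric mean of the slacks, which is concave. A nonnegative concave function on $K$ is at most $n+1$ times its average. So this law is $(n+1)$-warm for the uniform law.

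The values of $\kappa$ in these phases sum to at most
$$n+\sum_{1\le j\le\sqrt n}\min\{n,m/j^2\}=O\big(\min\{n^{3/2},\sqrt{mn}\}\big).$$

**Conclusion.** Apply Theorem 1 in each phase, with $M=\max\{e^9,n+1\}$ and with accuracy $\varepsilon$ divided by the number of phases. Markov kernels contract total variation distance, so the errors add. The cost bound holds from every point, so these errors do not affect the expected running time. Summing the iteration counts proves Theorem 2. ∎

## References

- [ALZ] F. Ascolani, H. Lavenant, G. Zanella. Entropy contraction of the Gibbs sampler under log-concavity. arXiv:2410.00858.
- [BGL] D. Bakry, I. Gentil, M. Ledoux. *Analysis and Geometry of Markov Diffusion Operators*. Springer, 2014.
- [BL] H. Brascamp, E. Lieb. On extensions of the Brunn–Minkowski and Prékopa–Leindler theorems. *J. Funct. Anal.*, 1976.
- [C] K. Clarkson. Las Vegas algorithms for linear and integer programming when the dimension is small. *J. ACM*, 1995.
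- [CCLY] M. Cohen, B. Cousins, Y. T. Lee, X. Yang. A near-optimal algorithm for approximating the John ellipsoid. COLT 2019.
- [CDWY] Y. Chen, R. Dwivedi, M. Wainwright, B. Yu. Fast MCMC sampling algorithms on polytopes. *JMLR*, 2018.
- [CK] Y. Chen, Y. Kook. On two proofs of $d^2$ mixing of weighted Dikin walks. arXiv:2608.28566.
- [CLM+] M. Cohen, Y. T. Lee, C. Musco, C. Musco, R. Peng, A. Sidford. Uniform sampling for matrix approximation. ITCS 2015.
- [FG] M. Fradelizi, O. Guédon. The extreme points of subsets of $s$-concave probabilities and a geometric localization theorem. *Discrete Comput. Geom.*, 2004.
- [FMW] M. Fradelizi, M. Madiman, L. Wang. Optimal concentration of information content for log-concave densities. *High Dimensional Probability VII*, 2016.
- [GKV] K. Gatmiry, J. Kelner, S. Vempala. Sampling polytopes with Riemannian HMC: faster mixing via the Lewis weights barrier. COLT 2024.
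- [GSTY] A. Gu, B. Shi, K. Tian, H. Yang. Polytope sampling at the speed of isoperimetry. arXiv:2610.23775.
- [K] Y. Kook. Beyond the $d^{2.5}$-mixing bound for Dikin walks on polytopes. arXiv:2607.13943.
- [KLS] R. Kannan, L. Lovász, M. Simonovits. Isoperimetric problems for convex bodies and a localization lemma. *Discrete Comput. Geom.*, 1995.
- [KN] R. Kannan, H. Narayanan. Random walks on polytopes and an affine interior point method for linear programming. *Math. Oper. Res.*, 2012.
- [KV] Y. Kook, S. Vempala. Gaussian cooling and Dikin walks: the interior-point method for logconcave sampling. COLT 2024.
- [LaS] G. Lawler, A. Sokal. Bounds on the $L^2$ spectrum for Markov chains and Markov processes. *Trans. AMS*, 1988.
- [LoV] L. Lovász, S. Vempala. The geometry of logconcave functions and sampling algorithms. *Random Structures & Algorithms*, 2007.
- [LP] G. Last, M. Penrose. *Lectures on the Poisson Process*. Cambridge University Press, 2017.
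- [LS] Y. T. Lee, A. Sidford. Solving linear programs with $\tilde O(\sqrt{\mathrm{rank}})$ linear system solves. arXiv:1910.08033.
- [LST] Y. T. Lee, R. Shen, K. Tian. Structured logconcave sampling with a restricted Gaussian oracle. COLT 2021.
- [Lu] Y. Lu. Quadratic mixing for the Lee–Sidford Dikin walk. arXiv:2610.22374.
- [LV] Y. T. Lee, S. Vempala. Convergence rate of Riemannian Hamiltonian Monte Carlo and faster polytope volume computation. STOC 2018.
- [S] Z. Song. Faster linear programming with $\sqrt{\mathrm{rank}}$ linear system solves. arXiv preprint, September 2026.
- [ZD] R. Zhang, C. De Sa. Poisson-minibatching for Gibbs sampling with convergence rate guarantees. arXiv:1911.09771.
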